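# Topological entropy of three-dimensional Reeb flows is $C^0$ lower semicontinuous

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the topological entropy of Reeb flows on a closed contact three-manifold is lower semicontinuous, in the $C^0$ topology, at every contact form. The same follows for geodesic flows on closed surfaces. This proves two conjectures of Alves, Dahinden, Meiwes and Pirnapasov, who established the generic case.

## 1. Introduction

Let $Y$ be a closed connected three-manifold. All forms, functions and metrics are $C^\infty$. Write $h_{\rm top}(\lambda)$ for the topological entropy of the Reeb flow of a contact form $\lambda$.

**Theorem 1.** *For every contact form $\lambda_0$ on $Y$ and every $\varepsilon>0$ there is $\delta>0$ such that*
$$h_{\rm top}(e^f\lambda_0)\ge h_{\rm top}(\lambda_0)-\varepsilon\qquad\text{whenever }\max|f|<\delta .$$

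The Reeb vector field depends on $df$, so the two flows need not be close. Applying the theorem to unit cotangent bundles gives the following.

**Corollary 2.** *On any closed surface, the topological entropy of the geodesic flow is $C^0$ lower semicontinuous at every Riemannian or Finsler metric.*

In particular, vanishing entropy is a $C^0$-closed condition among smooth contact forms for a given contact structure, and among smooth metrics.

**Previous results.** Alves–Meiwes [AM] and Hutchings [H5] proved lower semicontinuity in Hofer's metric for area-preserving surface maps. For Reeb flows, the best previous results known to us are those of Alves, Dahinden, Meiwes and Pirnapasov [ADMP]; see [R] for a recent account. They proved lower semicontinuity:

- at a $C^\infty$-open and dense set of contact forms;
- at right-handed forms on the tight $S^3$;
- at nondegenerate Riemannian metrics on orientable surfaces.

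Extending [ADMM], they also showed that positivity of entropy is $C^0$-robust for all Riemannian metrics on $T^2$. They conjectured Theorem 1, and Corollary 2 for Riemannian metrics on orientable surfaces. Their stability theorem needs a link of Reeb orbits in whose complement no orbit is contractible, which they obtain generically from a Birkhoff section. Theorem 1 has no hypothesis on the form or on the contact structure.

**Method.** Following [H5], we deform trivial holomorphic cylinders by stretching the neck along the perturbed form, and use the ECH index to keep them embedded. As in [ADMP], we detect entropy by homotopy classes in a link complement.

The cylinders in [H5] have small energy, which limits their breaking. Ours have energy of order $\delta T$, where the period $T$ is unbounded, so holomorphic planes could split off. The main new result, Proposition 8, rules this out uniformly in $T$. A sequence of such splittings would produce an invariant measure whose linking number is nearly minimal on a cycle representing a high class in embedded contact homology (ECH). The $U$-map shows that this is impossible.

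The linking filtration extends the knot filtration of [H4], and our use of short action windows is related to Irie's local ECH [I2]. We neither use nor answer the question in [H5] about transverse isotopy classes of Reeb links.

## 2. Background

### 2.1 Orbit sets and an intersection pairing

An *orbit* is a closed Reeb orbit, possibly multiply covered. An *orbit set* is a finite sum $\alpha=\sum m_h(\alpha)\,h$ of simple orbits with positive integer coefficients. We regard it both as a 1-current and as an invariant measure, whose mass is the action $\mathcal A(\alpha)$.

The set $\mathcal O_A$ of orbit sets of $\lambda_0$ with action at most $A$ is weakly compact. The set $\mathrm{Spec}$ of actions of all orbit sets of $\lambda_0$ is closed and has measure zero [I1].

We use holomorphic currents and broken currents as in [H2]. A current *from $\alpha$ to $\beta$* has positive ends $\alpha$ and negative ends $\beta$. In a symplectization its *energy* is $\mathcal A(\alpha)-\mathcal A(\beta)\ge0$, which vanishes only for sums of trivial cylinders. All our completed cobordisms are diffeomorphic to $\mathbb R\times Y$.

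Put $\xi=\ker\lambda_0$. Let $\tau$ trivialize $\xi$ over the relevant simple orbits, and let $\theta^\pm_\tau(h)\in\mathbb R$ be their rotation numbers at the two ends of a cobordism. For $Z\in H_2(Y,\alpha,\beta)$ and $Z'\in H_2(Y,\alpha',\beta')$, set
$$Z\bullet Z'=Q_\tau(Z,Z')+\sum_h m_h(\alpha)m_h(\alpha')\theta^+_\tau(h)-\sum_h m_h(\beta)m_h(\beta')\theta^-_\tau(h),$$
where $Q_\tau$ is the relative intersection pairing of [H1]. A similar expression appears in [CGHHL].

This pairing is symmetric, bilinear, independent of $\tau$, and additive under concatenation. Adding $S\in H_2(Y)$ to $Z$ changes it by $S\cdot[\alpha']$. We abbreviate $Z\bullet(\mathbb R\times c)$ to $Z\bullet c$, and allow $c$ to have real coefficients.

We use Siefring's asymptotic formula [S]. Two distinct half-cylinders asymptotic to the same nondegenerate orbit can be written as graphs $w,w'$ over the trivial cylinder, with
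$$w-w'=e^{\nu s}(\psi(t)+o(1)).\tag{1}$$
Here $\psi$ is an eigenfunction of the asymptotic operator, and its eigenvalue determines $\nu$. Nonzero eigenfunctions vanish nowhere, and each winding number occurs for at most two eigenvalues. The winding of $\psi$ per turn around the simple orbit is at most $\theta_\tau$ at positive ends and at least $\theta_\tau$ at negative ends [HWZ].

For distinct irreducible curves, the definition of $Q_\tau$ therefore gives
$$Z\bullet Z'=\#(Z\cap Z')+\sum_{+}(qq'\theta_\tau-\ell_\tau)+\sum_{-}(\ell_\tau-qq'\theta_\tau),\tag{2}$$
**with every term nonnegative**. The sums run over pairs of positive, respectively negative, ends at the same simple orbit. The numbers $q,q'$ are their multiplicities, and $\ell_\tau$ is the linking number of their braids.

In a symplectization, any two holomorphic currents pair nonnegatively. Indeed, a trivial cylinder has square zero, and any other irreducible curve is distinct from its translates.

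### 2.2 Embedded contact homology

We use $\mathbb Z/2$ coefficients and the following known results.

**(E1)** [H2] For nondegenerate $\lambda$, generic $J$ and $\Gamma\in H_1(Y)$, the complex $ECC(\lambda,\Gamma)$ is generated by orbit sets of class $\Gamma$ in which hyperbolic orbits have multiplicity one. The differential counts currents of ECH index $I=1$. Generators of action less than $A$ span a finite-dimensional subcomplex $ECC^A$. For generic $z\in Y$, counting $I=2$ currents through $(0,z)$ defines a chain map $U$. By Taubes' isomorphism with Seiberg–Witten Floer cohomology, the homology $ECH(\xi,\Gamma)$ and its $U$-map do not depend on $\lambda,J,z$.

**(E2)** [CGH, CGHR] There are a class $\Gamma$ with $c_1(\xi)+2PD(\Gamma)$ torsion, and nonzero $\sigma_0,\sigma_1,\ldots\in ECH(\xi,\Gamma)$, such that $U\sigma_{k+1}=\sigma_k$. For a fixed nondegenerate form, $\sigma_k$ has a representative of action $O(\sqrt k)$.

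**(E3)** Let $\lambda_+>\lambda_-$ be nondegenerate forms for $\xi$. The region between their graphs in the symplectization induces maps $ECH^a(\lambda_+,\Gamma)\to ECH^a(\lambda_-,\Gamma)$, for every $\Gamma$, whose direct limit is the identity of $ECH(\xi,\Gamma)$. If $\lambda_\pm=e^{\pm r}\lambda$, these are the inclusion-induced maps
$$ECH^{e^{-r}a}(\lambda,\Gamma)\to ECH^{e^ra}(\lambda,\Gamma).$$
Given finitely many levels $a$, and any cobordism-admissible $J$ with generic ends, the maps are induced by one chain map $\Phi$. If $\langle\Phi\alpha,\beta\rangle\ne0$, there is a broken $J$-holomorphic current from $\alpha$ to $\beta$ with $I=0$.

This comes from [HT, Theorem 1.9, Corollary 5.8] and the construction there: $\Phi$ counts index-zero Seiberg–Witten solutions for a large parameter, and one parameter serves finitely many levels. The equality $I=0$ follows from [CG, Theorem 5.1]. Compare [H3, Theorem 3.5] and [H4, §6.3].

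**(E4)** [H1] The index $I$ is additive under concatenation. For $S\in H_2(Y)$,
$$I(\mathbb R\times\alpha+S)=\langle c_1(\xi)+2PD[\alpha],S\rangle .$$
Adding a trivial cylinder does not change $I$ if the current's projection to $Y$ avoids a neighborhood of the orbit. A current without multiply covered components is embedded if its Fredholm index equals $I$.

### 2.3 Entropy

**(D1)** (Meiwes [M, Theorem 4].) Suppose $0<\varepsilon<h_{\rm top}(\lambda_0)$. There are a link $L$ of hyperbolic orbits and a hyperbolic horseshoe $K\subset Y\setminus L$ with entropy at least $h_{\rm top}(\lambda_0)-\varepsilon$. Each orbit in $K$ is the only orbit of the whole flow in its free homotopy class in $Y\setminus L$.

**(D2)** ([AP]; see also [M, §1.1].) Let $L'$ be a link of orbits of $\lambda$. The number of free homotopy classes in $Y\setminus L'$ containing an orbit of period at most $T$ has exponential growth rate at most $h_{\rm top}(\lambda)$.

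**(D3)** (Newhouse [N].) Entropy is upper semicontinuous in the $C^\infty$ topology.

### 2.4 Nondegenerate approximations

Fix a countable set $\mathcal D$ of simple orbits of $\lambda_0$ that contains all hyperbolic ones and is weakly dense among all simple orbits. Choose nondegenerate forms $\lambda_n\to\lambda_0$ in $C^\infty$, with kernel $\xi$, such that each $h\in\mathcal D$ is an orbit of $\lambda_n$ with the same parametrization for all large $n$. To obtain $\lambda_n$, multiply $\lambda_0$ by $e^g$, with $g$ small and generic among functions whose 1-jet vanishes on the first $n$ members of $\mathcal D$.

Choose generic $\lambda_n$-admissible almost complex structures $J_n\to J_0$. Let $T_0>0$ be a lower bound for all periods of $\lambda_0$ and the $\lambda_n$.

The next lemma is a variant of the isolation lemma in [H5].

**Lemma 3.** *Fix $A>0$, disjoint open sets $\mathcal V_0,\mathcal V_1$ of 1-currents covering $\mathcal O_A$, and finitely many simple hyperbolic orbits of $\lambda_0$. There is $\epsilon>0$ such that the following holds for large $n$. If $Z$ is a $J_n$-holomorphic current from $\alpha$ to $\beta$, with $\mathcal A(\alpha)\le A$ and energy at most $\epsilon$, then:*

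*(a) $\alpha$ and $\beta$ lie in the same $\mathcal V_i$;*

*(b) for each chosen orbit $h$, the current $Z$ is a multiple of $\mathbb R\times h$ plus a current whose projection avoids a neighborhood of $h$.*

*Proof.* Consider such currents with $n\to\infty$ and energy tending to zero. Their areas in unit slabs are bounded. After arbitrary translations, a subsequence converges as currents and locally as sets [DW, Proposition 1.9]. The limit has zero energy, so it is $\mathbb R\times\alpha'$ with $\alpha'\in\mathcal O_A$, as in [CGH, §3].

For a bump function $\chi$ of integral one, the 1-currents $\phi\mapsto\int_Z\chi(s-s_0)\,ds\wedge\phi$ form a continuous path from $\beta$ to $\alpha$ as $s_0$ varies. By the preceding paragraph, the path lies in $\mathcal V_0\cup\mathcal V_1$ when $\epsilon$ is small and $n$ is large. This proves (a).

For (b), take a closed tube $N$ around $h$ that meets no other simple $\lambda_0$-orbit of period at most $A$. By the same compactness, $Z$ misses $\mathbb R\times\partial N$. For large $n$, all $\lambda_n$-orbits in $N$ of period at most $A$ cover $h$. By homology, a component inside $\mathbb R\times N$ has equal total multiplicities at its two ends. It has zero energy, so it is $\mathbb R\times h$. ∎

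## 3. Linking with invariant measures

Fix a Riemannian metric on $Y$. For a simple orbit $h$, let $Y_h$ be the blow-up in which $h$ is replaced by its torus of normal directions. The Reeb field $R$ extends smoothly to $Y_h$.

Let $H_h$ be the harmonic 2-form Poincaré dual to $h$. Choose a smooth 1-form $\eta_h$ on $Y_h$ such that:

- $d\eta_h=-H_h$;
- $\eta_h$ has integral one on the boundary meridian;
- $\int\eta_h\wedge H=0$ for every harmonic 2-form $H$.

In tubular coordinates $(t,w)\in(\mathbb R/\mathbb Z)\times\mathbb C$, Hodge theory provides such a form as $\frac{\chi}{2\pi}d\arg w+\zeta$, with $\chi$ a cutoff and $\zeta$ smooth on $Y$. It is unique up to exact forms on $Y_h$.

For a finite invariant measure $\mu$, choose an invariant lift $\hat\mu$ to $Y_h$ and put
$$\mathrm{lk}(h,\mu)=\int\eta_h(R)\,d\hat\mu .$$
On the boundary torus, $\eta_h$ is closed and the flow has a single rotation number. Hence the time-$M$ averages of $\eta_h(R)$ there equal a constant up to $O(1/M)$. In particular, the choice of lift does not matter.

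Extend $\mathrm{lk}$ additively to orbit sets. Call $\mu$ *null-homologous* if $\int\phi(R)\,d\mu=0$ for all closed 1-forms $\phi$ on $Y$.

**Lemma 4.** *If $Z\in H_2(Y,\alpha,\beta)$ and $c$ is a null-homologous real combination of orbits, all for the same contact form, then*
$$\mathrm{lk}(\alpha,c)-\mathrm{lk}(\beta,c)=Z\bullet c .$$

*Proof.* On the blow-up along $\alpha\cup\beta$, the closed form $\eta_\alpha-\eta_\beta$ and the class "intersection with $Z$" have the same meridian periods. They differ by a class from $H^1(Y;\mathbb R)$, which vanishes on $c$.

It remains to evaluate the intersection class on each simple orbit $h$ of $c$. If $h\not\subset\alpha\cup\beta$, the value is $Z\bullet h$. Otherwise the lift of $h$ has the homology class of its $\tau$-pushoff plus $\theta_\tau(h)$ meridians. The value is then
$$Q_\tau(Z,\mathbb R\times h)+(m_h(\alpha)-m_h(\beta))\theta_\tau(h)=Z\bullet h.\qquad∎$$

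**Lemma 5.** *Let contact forms $\lambda^j$ converge smoothly to $\lambda_0$. Let $\alpha_j\to\alpha$ be orbit sets and $\mu_j\to\mu$ invariant measures for these forms, converging weakly. Then $\mathrm{lk}(\alpha_j,\mu_j)\to\mathrm{lk}(\alpha,\mu)$.*

*Proof.* By additivity and passage to subsequences, we may assume that $\alpha_j$ is a simple orbit converging to the $q$-fold cover of a simple orbit $h$. Near $h$ it has strands $w_1(t),\dots,w_q(t)$. We can take
$$\eta_{\alpha_j}=\frac{\chi}{2\pi}\sum_i d\arg(w-w_i(t))+\zeta_j,\qquad \zeta_j\to q\zeta\ \text{ smoothly}.$$

Fix $M$. Let $u_j$ and $u$ be the time-$M$ averages of $\eta_{\alpha_j}(R_{\lambda^j})$ and $\eta_h(R_{\lambda_0})$. Away from $h$, we have $u_j\to qu$ locally uniformly.

Suppose that points $y_j\in Y_{\alpha_j}$ approach $h$. The difference between the trajectory of $y_j$ and any strand solves a linear equation converging to the linearized equation along $h$. Thus every limit value of $u_j(y_j)$ is a sum of $q$ values of $u$ on the boundary torus. Those values lie within $C/M$ of a constant, with $C$ independent of $M$.

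Interpolate between that constant near $h$ and $u$ elsewhere. This gives a continuous function $v$ on $Y$ with $|u-v|\le2C/M$, and with $|u_j-qv|\le3qC/M$ for large $j$. Time averaging does not change integrals against invariant measures. Now integrate, let $j\to\infty$, and then let $M\to\infty$. ∎

The following Sard-type statement lets us handle arbitrarily degenerate families of orbits.

**Lemma 6.** *Let $\mu$ be a null-homologous invariant measure of $\lambda_0$. The set of values $\mathrm{lk}(\alpha,\mu)$, over all orbit sets $\alpha$ of $\lambda_0$, has Lebesgue measure zero.*

*Proof.* **Reduction to an estimate.** Countably many local first-return maps $g$, each centered on a simple orbit, account for all simple orbits as their fixed points. For a fixed point $x$, let $f(x)$ be the linking number of its orbit with $\mu$.

A fixed point where $g-\mathrm{id}$ vanishes to finite order lies on a regular zero arc of some derivative of a component of $g-\mathrm{id}$. Countably many arcs suffice. On each arc, the finite-order zeros of the restriction of $g-\mathrm{id}$ are isolated.

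So $\mathrm{Fix}(g)$ is a countable union of points and of compact sets $\Sigma$ of the following kind. In suitable coordinates, $\Sigma$ lies in a linear subspace $\Pi$ of dimension one or two, and $(g-\mathrm{id})|_\Pi$ vanishes to infinite order on $\Sigma$. We will show that
$$|f(x)-f(y)|=O(|x-y|^l)\quad\text{for nearby }x,y\in\Sigma\text{ and every }l.\tag{3}$$

This suffices. A product of $p$ such sets is covered by $O(r^{-2p})$ cubes of side $r$. On each cube, $f(x_1)+\dots+f(x_p)$ varies by $O(r^{2p+1})$. Its image therefore has measure zero.

**Coordinates.** Since $g$ preserves an area form, $Dg$ is unipotent on $\Sigma$. After subdividing $\Sigma$, the maps $(1-t)\mathrm{id}+tg$, $0\le t\le1$, are uniformly bi-Lipschitz embeddings of a disc around $\Sigma$. Use this isotopy to trivialize the suspension of $g$. We obtain an embedded tube $(\mathbb R/\mathbb Z)\times D\subset Y$ in which trajectories project to polygonal paths with vertices $w_j=g^j(w_0)$.

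Put $\epsilon=|x-y|^{20l}$ and $M=\epsilon^{-1/20}$. For $p\in[x,y]$, flatness and area preservation give
$$g(p)=p+O(\epsilon),\qquad Dg(p)=V+O(\epsilon),$$
with $V$ unipotent and bounded. Note that $V^j=I+j(V-I)$.

**Trajectories meeting the segment.** Consider a trajectory, other than those of $x$ and $y$, whose projection passes through $p\in[x,y]$. Follow it for $M$ turns in each direction.

We have $w_0-p=O(\epsilon)$. While $|w_j-p|\le\epsilon^{1/2}$, we also have
$$w_{j+1}-p=V(w_j-p)+O(\epsilon).$$
Induction, forwards and backwards, gives $|w_j-p|=O(M^2\epsilon)\le\epsilon^{1/2}$ for $|j|\le M$.

Every subarc of this path winds at most once around $x$. This is clear if $|p-x|>2\epsilon^{1/2}$. Otherwise $v_j=w_j-x$ satisfies
$$v_{j+1}=(V_0+O(\epsilon^{1/2}))v_j,\qquad V_0=Dg(x).$$
The vector $V_0^{-j}v_j$ changes by a relative amount $O(M^2\epsilon^{1/2})$ at each step. Hence
$$v_j=V_0^jv_0+O(M^4\epsilon^{1/2})|v_0|.$$
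The straight path $(I+t(V_0-I))v_0$, $|t|\le M$, stays at distance at least $|v_0|/(CM)$ from zero. Since $M^5\epsilon^{1/2}$ is small, the winding bound follows. The same argument applies to $y$.

**The estimate.** Let $a=\frac1{2\pi}\mathrm{Arg}\frac{w-x}{w-y}$, the principal branch on $D\setminus[x,y]$. Let $\chi$ be a compactly supported cutoff on $D$, equal to one on a fixed disc around $\Sigma$. The form $d(\chi a)$ extends to a closed form $\phi$ on the blow-up of $Y$ along the two orbits. Comparing meridian periods as in Lemma 4 gives
$$f(x)-f(y)=\int\phi(R)\,d\hat\mu .$$

Take a trajectory segment of duration $T_0M/4$. If it misses $(\mathbb R/\mathbb Z)\times[x,y]$, the integral of $\phi$ along it is a difference of two values of $\chi a$. Otherwise it is the difference of the two windings just estimated. In either case its absolute value is at most $2$. By continuity this also holds on the boundary tori.

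Invariance of $\hat\mu$ now gives $|f(x)-f(y)|=O(1/M)$, which is (3). ∎

## 4. Planes do not split off

A *$\delta$-insertion of $J_n$* is a $d(e^s\lambda_n)$-compatible almost complex structure on $\mathbb R\times Y$ that equals $J_n$ where $|s|\ge\delta$. After reparametrizing $s$ outside $[-\delta,\delta]$, it is admissible for the product cobordism from $e^{2\delta}\lambda_n$ to $e^{-2\delta}\lambda_n$.

By Stokes' theorem, a holomorphic current from $\alpha$ to $\beta$ satisfies
$$\mathcal A(\beta)\le e^{2\delta}\mathcal A(\alpha),\tag{4}$$
where actions refer to $\lambda_n$.

An *$h$-cylinder* is a holomorphic cylinder from $h$ to $h$ in the relative class of $\mathbb R\times h$. We take limits of these by SFT compactness [BEHWZ]. The insertions will either converge or stretch the neck along a graph in $\{|s|<\delta\}$. Levels of a limit building in the upper or lower symplectization of $\lambda_n$ are called *outer*.

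By exactness, every component of a limit building has a positive end. So the building is a tree in which each component has exactly one positive end. Its *trunk* is the path from the top end to the bottom end. Each branch off the trunk is capped by planes.

**Lemma 7.** *Let $h$ be a simple hyperbolic orbit of $\lambda_0$. For small $\delta$ and large $n$, limits of $h$-cylinders as above have no outer levels, and every $\delta$-insertion of $J_n$ has an $h$-cylinder.*

*Proof.* By (4), the outer levels have total energy at most $(e^{2\delta}-1)\mathcal A(h)$. By Lemma 3(b), a top outer level would be just $\mathbb R\times h$. A bottom outer level would be $\mathbb R\times h$ plus a current without negative ends. That current is empty, since otherwise its energy is at least $T_0$. Stability excludes both levels.

For $J_n$, the only $h$-cylinder is the trivial one, and it is regular. The compactness just proved shows that the count is odd for generic insertions. It then gives existence for all insertions. ∎

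The constants in the next statement do not depend on $\gamma$.

**Proposition 8.** *There are $\delta_0>0$ and $n_0$ such that, for $n\ge n_0$, no $\delta_0$-insertion $J$ of $J_n$ admits the following configuration:*

- *a simple orbit $\gamma$ of $\lambda_n$ that is also a hyperbolic orbit of $\lambda_0$;*
- *an irreducible $J$-holomorphic curve $W$ from $\gamma$ to $\gamma+c$, where $c$ is a nonempty orbit set;*
- *a broken $J_n$-holomorphic current $P$ from $c$ to the empty set, with $[W]+[P]=[\mathbb R\times\gamma]$.*

*Proof.* Suppose that configurations $(\gamma_n,W_n,c_n,P_n)$ exist for $\delta_n$-insertions $\hat J_n$, along a subsequence with $\delta_n\to0$. By (4), $\mathcal A(\gamma_n)\to\infty$.

**Step 0: constants and the limit measure.** Take $\Gamma$ and $\sigma_k$ from (E2). Apply (E2) to a fixed form larger than all the $\lambda_n$, and then apply (E3). We obtain $k$ and $A\notin\mathrm{Spec}$ such that $\sigma_k$ is represented in $ECC^A(\lambda_n,\Gamma)$ for every $n$, and
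$$k>eA/T_0.\tag{5}$$
Put $A'=e^2A$.

Choose finitely many distinct simple hyperbolic orbits of $\lambda_0$, each of period greater than $A$, whose classes span the subspace of $H_1(Y;\mathbb Q)$ spanned by all such orbits. Let $B$ be their sum. For large $n$, the class $[\gamma_n]$ lies in this subspace.

The probability measures $\mu_n=c_n/\mathcal A(c_n)$ are null-homologous. Passing to a subsequence, they converge to a null-homologous invariant probability measure $\mu$ of $\lambda_0$. Write
$$F_n=\mathrm{lk}(\cdot,\mu_n),\qquad F=\mathrm{lk}(\cdot,\mu).$$
Let $b_n$ be the minimum of $F_n$ over orbit sets of class $\Gamma$ and action at most $A'$. By Lemma 5, we may assume $b_n\to b\in\mathbb R$.

For $Z\in H_2(Y,\alpha,\beta)$, compute $Z\bullet P_n$ by placing $Z$ above $P_n$, and then below it. Together with Lemma 4 this gives
$$P_n\bullet\alpha-P_n\bullet\beta=Z\bullet c_n=\mathcal A(c_n)\big(F_n(\alpha)-F_n(\beta)\big).\tag{6}$$
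So $F_n$ does not increase along $J_n$-holomorphic currents. Also $P_n\bullet\beta\ge0$ for every $\beta$. Hence, for $\alpha$ of class $\Gamma$ and action at most $A'$,
$$P_n\bullet\alpha=0\quad\Longrightarrow\quad F_n(\alpha)=b_n.\tag{7}$$

**Step 1: a cycle of nearly minimal linking.** We prove the following.

> $(*)$ For each $\kappa>0$ and all large $n$, the class $\sigma_k$ is represented by a cycle $x_n\in ECC^A(\lambda_n,\Gamma)$ all of whose generators satisfy $F_n<b_n+\kappa$.

By Lemma 6, choose $b'\in(b,b+\kappa)$ that is not a value of $F$. For large $n$, we have $b_n<b'<b_n+\kappa$. Call a generator *low* if $F_n<b'$, and *high* otherwise. The low generators span a subcomplex of $ECC^A(\lambda_n,\Gamma)$. It suffices to show that the quotient is acyclic.

The sets $\{F<b'\}$ and $\{F>b'\}$ partition $\mathcal O_A$ into two compact sets. By Lemmas 3(a) and 5, there is $\epsilon>0$ such that, for large $n$, no current of energy at most $\epsilon$ joins a high generator to a low one. Decrease $\epsilon$ so that Lemma 3(b) applies to the orbits of $B$, with action bound $A+\mathcal A(B)$.

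Choose levels $a_0<0<a_1<\dots<a_p=A$, with consecutive differences less than $\epsilon$, such that no $a_j$ or $a_j+\mathcal A(B)$ lies in $\mathrm{Spec}$. For large $n$, these numbers stay a fixed distance from the actions of $\lambda_n$. Each window complex splits:
$$ECC^{a_{j+1}}(\lambda_n,\Gamma)/ECC^{a_j}(\lambda_n,\Gamma)=E_j^{\rm low}\oplus E_j^{\rm high}.$$
It suffices to show that every $E_j^{\rm high}$ is acyclic. Suppose one is not.

Let $G$ be the window complex in class $\Gamma+[B]$ between the levels $a_j+\mathcal A(B)$ and $a_{j+1}+\mathcal A(B)$. A generator of action less than $A$ contains no orbit of $B$. By Lemma 3(b) and (E4), the map $\beta\mapsto\beta+B$ identifies $E_j^{\rm high}$ with a direct summand of $G$.

Let $\Phi$ be the chain map (E3) for $\hat J_n$. Since $\delta_n\to0$, it preserves the two filtration levels defining $G$ and induces isomorphisms on their homologies. It therefore induces an automorphism of the finite group $H(G)$, and some power $\Phi^r$ induces the identity.

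Include our summand in $G$, apply $\Phi^r$, and project back. The resulting map is the identity on nonzero homology, so it is not nilpotent. The directed graph of its nonzero matrix entries thus contains a cycle. We obtain generators
$$\alpha_0,\alpha_1,\dots,\alpha_q=\alpha_0=\beta+B,\qquad\beta\text{ high},$$
and broken $\hat J_n$-holomorphic currents $Z_i$ from $\alpha_{i-1}$ to $\alpha_i$ with $I(Z_i)=0$. Their concatenation has class $\mathbb R\times\alpha_0+S$ for some $S\in H_2(Y)$.

Since $c_1(\xi)+2PD(\Gamma)$ is torsion, (E4) gives $S\cdot[B]=0$. For each orbit $h$ of $B$, Lemma 7 provides a $\hat J_n$-holomorphic $h$-cylinder. It has square zero, so by (2) it pairs nonnegatively with every holomorphic current. Hence
$$S\cdot[h]=\sum_iZ_i\bullet h\ge0.$$
These numbers sum to $S\cdot[B]=0$, so each vanishes. Consequently $S\cdot[\gamma_n]=0$, and
$$0=\sum_iZ_i\bullet\gamma_n=\sum_i\big(Z_i\bullet W_n+P_n\bullet\alpha_i\big).$$

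Since $\mathcal A(\gamma_n)\to\infty$, the curve $W_n$ is not a component of any $Z_i$. All terms on the right are therefore nonnegative, and so they vanish. In particular $P_n\bullet\beta=0$. By (7), $\beta$ is low, a contradiction. This proves $(*)$.

We now contradict $(*)$ in two complementary cases.

**Step 2: some $z\in\operatorname{supp}\mu$ lies on no orbit of period at most $A$.** Choose generic points $z_n\to z$. We have $Ux_n\ne0$. Letting $\kappa\to0$ slowly in $(*)$, we obtain $J_n$-holomorphic currents $Z_n$ through $(0,z_n)$, with ends of action less than $A$, such that
$$Z_n\bullet\mu_n\to0.\tag{8}$$

As in Lemma 3, a subsequence converges to a $J_0$-holomorphic current $Z$ through $(0,z)$. Its area bound prevents it from containing the product of $\mathbb R$ with the trajectory of $z$. So for small $r$, the holomorphic disc
$$\Delta_z=\{(s,\varphi^t(z)):|s|,|t|\le r\},$$
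where $\varphi^t$ is the Reeb flow, meets $Z$ positively and has boundary disjoint from $Z$.

Both properties persist for $Z_n$ and the corresponding $\lambda_n$-discs centered at all points of a fixed neighborhood $V$ of $z$. Thus, whenever a trajectory is in $V$, it meets the projection of a nontrivial component of $Z_n$ within time $r$, forwards or backwards. By (2),
$$Z_n\bullet\mu_n\ge\mu_n(V)/(2r).$$
Since $\liminf\mu_n(V)>0$, this contradicts (8).

**Step 3: every point of $\operatorname{supp}\mu$ lies on an orbit of period at most $A$.** Then $\mu=\int h\,d\nu(h)$, for a finite measure $\nu$ on the set of simple orbits of period at most $A$.

*Replacing $\mu$ by finitely many orbits.* Use the seminorm
$$\|\mu'\|=\sup_{\alpha\in\mathcal O_{A'}}|\mathrm{lk}(\alpha,\mu')|.$$
By Lemma 5 and compactness, these simple orbits can be partitioned into finitely many Borel sets, each of constant real homology class and of diameter less than $1/10$ in this seminorm. One piece has $\nu$-mass $m>0$. Concentrate that mass on one of its orbits.

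Subdivide the other pieces much more finely and treat them in the same way. Finally, move each chosen orbit to a nearby member of $\mathcal D$. We obtain a null-homologous finite sum $\mu'=\sum m_ih_i$, with distinct $h_i\in\mathcal D$ and positive coefficients, such that
$$m_1\ge m,\qquad\|\mu-\mu'\|<m/5.$$

Fix $n$ so large that all $h_i$ are orbits of $\lambda_n$, that $(*)$ holds with $\kappa=m/2$, and that
$$|F_n(\alpha)-\mathrm{lk}(\alpha,\mu')|<m/5\tag{9}$$
for all $\lambda_n$-orbit sets of action at most $A'$. Lemma 5 makes the last condition possible.

*Making $h_1$ elliptic.* Choose a nondegenerate form $\lambda'=e^g\lambda_n$ with $|g|<1$ as follows. The 1-jet of $g$ vanishes on $h_1$, and its 2-jet vanishes on the other $h_i$. The orbit $h_1$ is elliptic for $\lambda'$, with irrational rotation number $\theta'$ satisfying
$$|\theta'-\theta|<T_0/(20eA),\tag{10}$$
where $\theta$ is its rotation number for $\lambda_n$. This is possible because the normal Hessian of $g$ changes the linearized equation arbitrarily, while cutting off in a thin tube keeps $|g|$ small. Choose a generic admissible almost complex structure for $\lambda'$.

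We claim that nontrivial irreducible curves with ends of action less than $eA$ and with $Z\bullet h_1=0$ stay a fixed distance from $\mathbb R\times h_1$. Otherwise, take a sequence approaching it, and pass to a limiting broken current in the same relative class [H2, §5.3].

Each nontrivial component of the limit pairs to zero with $h_1$. By (2) and the irrationality of $\theta'$, it neither meets $\mathbb R\times h_1$ nor has an end at $h_1$. So the limit misses $\mathbb R\times\partial N$ for a thin tube $N$ around $h_1$, and so do the curves far along the sequence. Being connected, those curves lie inside $\mathbb R\times N$. They are then trivial, as in Lemma 3(b). This proves the claim.

Define $U$ for $\lambda'$ using a generic point very close to $h_1$. Every current counted by $U$ below action $eA$ then satisfies $Z\bullet h_1>0$.

*The contradiction.* Consider the cobordisms from $e\lambda_n$ to $\lambda'$, and from $\lambda'$ to $e^{-1}\lambda_n$. In both, the cylinders $\mathbb R\times h_i$ are disjoint and symplectic. Choose admissible almost complex structures making them holomorphic, and let $\Phi_+,\Phi_-$ be the chain maps of (E3).

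The cycle $\Phi_-U^k\Phi_+x_n$ represents $\sigma_0\ne0$. Hence there is a chain of broken currents
$$\alpha\longrightarrow\alpha_0\longrightarrow\cdots\longrightarrow\alpha_k\longrightarrow\beta .$$
Here $\alpha$ is a generator of $x_n$, the $\alpha_j$ have $\lambda'$-action less than $eA$, and $\beta$ has $\lambda_n$-action less than $A'$.

By (5), two of the $\alpha_j$ have the same multiplicity of $h_1$. The currents between them pair with $h_1$ to give an integer, because the rotation terms cancel. That integer is positive, so it is at least one.

Every other component of the chain pairs nonnegatively with every $h_i$, except possibly for copies of $\mathbb R\times h_1$ in the two cobordisms. These have square $\pm(\theta-\theta')$, so by (10) they contribute at least $-1/10$ in total. The total class $Z$ therefore satisfies $Z\bullet\mu'\ge9m/10$.

Lemma 4 and (9) now give $F_n(\alpha)-F_n(\beta)>m/2$. But $F_n(\alpha)<b_n+m/2$ and $F_n(\beta)\ge b_n$. This contradiction completes the proof. ∎

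## 5. Proof of Theorem 1

We may assume $0<\varepsilon<h_{\rm top}(\lambda_0)$. Take $L$ and $K$ from (D1).

### 5.1 Discarding peripheral orbits

A loop in $Y\setminus L$ is *peripheral* if it is homotopic into a boundary torus of the link exterior. Only $O(T^2)$ peripheral classes have representatives of length $O(T)$ in the exterior.

To see this, fix a boundary torus and collapse the prime summands not containing it. If the remaining summand is a solid torus, there are $O(T)$ classes. Otherwise it has a nonpositively curved metric with totally geodesic flat boundary [Le, Theorems 3.2 and 3.3]. Closed boundary geodesics then minimize length in their classes, which gives the bound.

Let $\mathcal G(T)$ be the set of simple nonperipheral orbits in $K$ of period at most $T$. The periodic orbits of a horseshoe grow at the rate of its entropy. Thus
$$\limsup_{T\to\infty}\frac1T\log|\mathcal G(T)|\ge h_{\rm top}(\lambda_0)-\varepsilon.\tag{11}$$

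Choose $\delta\le\delta_0$ with $e^{2\delta}\le2$, small enough for Lemma 7 to apply to the components of $L$. Let $\lambda=e^f\lambda_0$ be nondegenerate, with $|f|<\delta$. We will prove
$$h_{\rm top}(\lambda)\ge e^{-\delta}\big(h_{\rm top}(\lambda_0)-\varepsilon\big).\tag{12}$$

### 5.2 Deforming the cylinders

Fix $T\ge1$. Choose $n$ so large that:

- Proposition 8 applies, and Lemma 7 applies to $L$;
- the orbits in $L\cup\mathcal G(T)$ are hyperbolic orbits of $\lambda_n$, with unchanged rotation numbers;
- the graph on which $e^s\lambda_n$ restricts to $\lambda$ lies in $\{|s|<\delta\}$;
- each $\gamma\in\mathcal G(T)$ is the only $\lambda_n$-orbit of period at most $2T$ in its class in $Y\setminus L$.

For the last condition, a sequence of competing orbits would subconverge to a $\lambda_0$-orbit. The limit cannot cover a component of $L$, by hyperbolicity. By (D1) it is $\gamma$, which contradicts the nondegeneracy of $\gamma$.

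Choose a generic family $J^\rho$, $\rho\in[0,\infty)$, of $\delta$-insertions that starts at $J_n$ and stretches the neck along the graph of $\lambda$. Consider the space of pairs consisting of $\rho$ and a tuple of $J^\rho$-holomorphic $h$-cylinders $C_h$, one for each $h\in L\cup\mathcal G(T)$.

The cylinders are distinct, somewhere injective and of index zero. So this space is a one-manifold. Its only boundary point is the trivial tuple at $\rho=0$. Let $\mathcal N$ be the component of that point; it is a half-open interval.

By (E4), each tuple is embedded. Write $Z=\bigcup_{h\subset L}C_h$. Along $\mathcal N$, the surface $Z$ is isotopic to $\mathbb R\times L$ through embedded cylinders with fixed asymptotics. By isotopy extension, for a thin tube $N$ around $L$ and large $s$, both inclusions
$$\{\pm s\}\times(Y\setminus N)\hookrightarrow(\mathbb R\times Y)\setminus Z\tag{13}$$
are homotopy equivalences.

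**Claim.** *Take an SFT limit along $\mathcal N$, with $\rho$ convergent or tending to infinity. Every $\lambda_n$-orbit on the trunk of the limit of $C_\gamma$ equals $\gamma$. Consequently all outer trunk components are trivial cylinders.*

By Lemma 7, $Z$ develops no outer levels. It is therefore uniformly close to $\mathbb R\times L$ for large $|s|$. A trunk orbit as in the claim is a limit of loops generating $\pi_1(C_\gamma)$, at heights tending to $\pm\infty$.

If this orbit covered a component of $L$, then (13) would make $\gamma$ peripheral. So it lies in $Y\setminus L$, where (13) shows that it is homotopic to $\gamma$. Its action is at most $2T$, so it equals $\gamma$. An outer trunk component now has zero energy, which proves the claim.

Suppose $\rho$ converges. By the claim, the limit of $C_\gamma$ is either a cylinder or a configuration excluded by Proposition 8. Thus $\rho$ is proper on $\mathcal N$. Since $\mathcal N$ is noncompact, it contains a sequence with $\rho\to\infty$.

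Take a limit of such a sequence. Let $X_+$ and $X_-$ be the completed regions above and below the graph of $\lambda$. Let $Z^\pm$ and $C_\gamma^\pm$ be the corresponding levels. There are no levels above $X_+$.

The negative ends of $Z^+$ have total $\lambda$-action at most $2\mathcal A(L)$. Their underlying simple orbits form a link $L'$, which belongs to a finite list independent of $T$.

The trunk leaves $C_\gamma^+$ at a $\lambda$-orbit $\gamma'$ of period at most $e^\delta T$. Let $\ell_\gamma\subset X_+\setminus Z^+$ be a slice far down that end. Then:

> $(**)$ The loops $\ell_\gamma$, $\gamma\in\mathcal G(T)$, are pairwise not freely homotopic in $X_+\setminus Z^+$.

Indeed, a homotopy has compact image, so it also avoids $Z$ far along the sequence. There $\ell_\gamma$ is homotopic to $\gamma$ along $C_\gamma$. Now (13) and (D1) give $(**)$.

### 5.3 Few orbits collapse onto the link

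We show that only polynomially many $\gamma\in\mathcal G(T)$ have $\gamma'$ covering a component of $L'$. Constants here may depend on $\lambda$ and $L$, but not on $T$, $n$ or $\gamma$.

First we prove
$$Z^+\bullet C_\gamma^+\le C_1T.\tag{14}$$
The pairings of corresponding levels of the two buildings sum to $(\mathbb R\times L)\bullet\gamma=0$. Symplectization levels contribute nonnegatively. In $X_-$, negative contributions can come only from irreducible curves $D$ common to $Z^-$ and $C_\gamma^-$.

Any negative ends of such a $D$ lie on $L$, whereas the trunk component of $C_\gamma^-$ has a negative end at $\gamma$. So $D$ is covered by a component off the trunk, whose ends are contractible in $Y$. The ends of $D$ are therefore rationally null-homologous, and $D\bullet D$ depends only on those ends.

These ends belong to a fixed finite list, so $D\bullet D$ is bounded below. By action, $Z^-$ has $O(1)$ components and $C_\gamma^-$ has $O(T)$ components, counted with multiplicity. This proves (14).

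Now fix a component $h$ of $L'$, with rotation number $\theta$, and suppose $\gamma'$ is its $m$-fold cover. Then $m=O(T)$. Near $h$, write the ends of $Z^+$ as strands $w_1(s,t),\dots,w_p(s,t)$, with $t\in\mathbb R$ and $p=O(1)$. Write the trunk end as $w(s,t)$, of period $m$ in $t$.

All these functions have period $m\,p!$. Applying (1) on that cover gives
$$w-w_j=e^{\nu_js}(\psi_j(t)+o(1)).$$
Let $\omega_j$ be the winding of $\psi_j$ per turn. By (2) and (14),
$$\omega_j\ge\theta,\qquad m\sum_j(\omega_j-\theta)\le C_1T.$$
For fixed $m$, each integer $m\,p!\,\omega_j$, and hence each $\nu_j$, has $O(T)$ possible values.

Split each eigenspace minus zero into two convex sets, using a lexicographic sign. Define the *type* of $\gamma$ to consist of $h$, $m$, the $\nu_j$, and the signs of the $\psi_j$. There are polynomially many types.

If two trunk ends $w,w'$ have the same type, every convex combination of $\psi_j$ and $\psi_j'$ is a nonzero eigenfunction, so it vanishes nowhere. For $s\ll0$, the straight homotopy from $w(s,\cdot)$ to $w'(s,\cdot)$ therefore avoids all strands of $Z^+$. By $(**)$, each type occurs for at most one $\gamma$. This gives the polynomial bound.

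### 5.4 Conclusion

For all other $\gamma$, the orbit $\gamma'$ lies in $Y\setminus L'$. A homotopy between two such orbits in $Y\setminus L'$ could be placed far down the negative end of $X_+$, where it would avoid $Z^+$. By $(**)$, these orbits lie in distinct classes.

So the number of classes in $Y\setminus L'$ containing a $\lambda$-orbit of period at most $e^\delta T$ is at least $|\mathcal G(T)|$ minus a fixed polynomial in $T$. Choose a sequence of values of $T$ realizing (11), along which $L'$ is constant. Then (D2) gives (12).

Nondegenerate forms are $C^\infty$-dense, so (D3) extends (12) to every $e^f\lambda_0$ with $|f|<\delta$. Since $\varepsilon$, and then $\delta$, may be taken arbitrarily small, Theorem 1 follows. ∎
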